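\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
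\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divergence}{div}

\title[Large minimal hypersurfaces in all dimensions]{Generic existence of minimal hypersurfaces with arbitrarily large area in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $C^\infty$-generic metric on a closed manifold of any dimension $n+1\geq 3$, we prove that every nonempty open set is met by connected minimal hypersurfaces of optimal regularity and arbitrarily large area. This extends a theorem of Chodosh--Mantoulidis beyond dimension seven. We further show that the manifold is a Hausdorff limit of embedded minimal hypersurfaces. The proof uses neither bumpy metrics nor a multiplicity one theorem. It rests on a connecting lemma valid for every metric: given $N$ conformal bumps, one of the $2^N$ metrics obtained by switching them on or off has a minimal hypersurface that meets the supports of all $N$ bumps.
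\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations.}

By the min-max theory of Almgren \cite{Alm} and Pitts \cite{Pitts} and the regularity theory of Schoen--Simon \cite{SS}, every closed Riemannian manifold $(M^{n+1},g)$ with $n\geq 2$ contains a closed minimal hypersurface of \emph{optimal regularity}. This means that it is smooth and embedded outside a closed set of dimension at most $n-7$. Much of the later work on the subject has been driven by the following problem.

\begin{conjecture}[S.-T. Yau \cite{Yau}]\label{Conj: Yau}
There are infinitely many closed immersed minimal surfaces in any closed Riemannian three-manifold.
\end{conjecture}

For $3\leq n+1\leq 7$, infinitely many embedded minimal hypersurfaces were found by Marques--Neves \cite{MN} when $\Ric>0$, by Irie--Marques--Neves \cite{IMN} for generic metrics, and by Song \cite{Song} for all metrics. For generic metrics their union is dense \cite{IMN}, and a sequence of them equidistributes on average \cite{MNS}. For $n+1\geq 8$, Y.~Li \cite{Li1} obtained infinitely many minimal hypersurfaces of optimal regularity for generic metrics.

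These theorems do not say that any one of the hypersurfaces is large. The min-max values tend to infinity, but a min-max varifold may consist of many components of bounded area, or of one such component with high multiplicity. This leads to a stronger form of Conjecture \ref{Conj: Yau}, which we state for generic metrics.

\begin{conjecture}\label{Conj: large}
For a generic metric on a closed manifold of dimension $n+1\geq3$, there are connected minimal hypersurfaces of optimal regularity and arbitrarily large area.
\end{conjecture}

The known results concern the range $3\leq n+1\leq 7$. There, Chodosh--Mantoulidis \cite{CM1} proved Conjecture \ref{Conj: large} for bumpy metrics, using the multiplicity one theorem of Zhou \cite{Zhou2} (see \cite{CM2} for dimension three). Y.~Li \cite{Li2} showed that the Morse index can be made large at the same time. Stevens--Sun \cite{StS} treated all analytic metrics, and showed that a smooth metric without large minimal hypersurfaces must carry uncountably many stable ones.

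All of these arguments depend on the deformation theory of smooth minimal hypersurfaces. For a bumpy metric \cite{White} they form a countable set, and each of them persists when the metric is perturbed. In dimension eight, Y.~Li and Z.~Wang \cite{LW8} have proved a generic regularity theorem, but no comparable structure theory is available in general dimensions. A singular minimal hypersurface is not known to survive a perturbation of the metric. Thus even a dense set of metrics with large minimal hypersurfaces would not directly give a generic set.

The purpose of this paper is to prove Conjecture \ref{Conj: large} in every dimension, by an argument that never deforms a given minimal hypersurface.

\subsection{Statement of the main results.}

Throughout, $M^{n+1}$ is a closed connected smooth manifold with $n\geq2$. Minimal hypersurfaces are closed and have optimal regularity (Definition \ref{Def: minimal}). They may be disconnected unless we say otherwise. We write $\mc M$ for either the space of all smooth metrics on $M$ or a single conformal class, with the $C^\infty$ topology. A property is \emph{generic} if it holds on a residual subset of $\mc M$. Our main theorem proves Conjecture \ref{Conj: large} and also prescribes a place that the hypersurfaces must visit.

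\begin{theorem}\label{Thm: main}
For a generic $g\in\mc M$ the following holds. For every nonempty open set $U\subset M$ and every $A>0$, there is a connected minimal hypersurface $\Sigma\subset(M,g)$ with
\[
\Sigma\cap U\neq\emptyset\qquad\text{and}\qquad \Area_g(\Sigma)>A .
\]
\end{theorem}

On the way, we show that a single embedded minimal hypersurface can be made almost dense.

\begin{theorem}\label{Thm: Hausdorff}
For a generic $g\in\mc M$, there are minimal hypersurfaces $\Sigma^k\subset (M,g)$ converging to $M$ in the Hausdorff distance.
\end{theorem}

The components of each $\Sigma^k$ are pairwise disjoint, so this is stronger than the density of the union of all minimal hypersurfaces. Frankel's theorem holds for hypersurfaces of optimal regularity \cite[Section 2]{Zhou1}, and we obtain the following consequence.

\begin{corollary}
For a generic metric of positive Ricci curvature, $M$ is a Hausdorff limit of connected minimal hypersurfaces.
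\end{corollary}

Both theorems come from the next result, which has no genericity assumption.

\begin{theorem}[Connecting lemma]\label{Thm: connecting}
Let $g$ be any smooth metric on $M$, and let $\varphi_1,\dots,\varphi_N$ be nonnegative smooth functions, none identically zero. For $I\subset\{1,\dots,N\}$ put
\[
g_I:=\exp\Big(2\sum_{i\in I}\varphi_i\Big)\,g .
\]
Then for at least one $I$ there is a minimal hypersurface $\Sigma\subset (M,g_I)$ with
\[
\Sigma\cap\spt\varphi_i\neq\emptyset\qquad\text{for all } i=1,\dots,N .
\]
Moreover, the area and the Morse index of $\Sigma$ are bounded by a constant $k=k(g,\varphi_1,\dots,\varphi_N)$, and the same $k$ works for all metrics in a neighborhood of $g$.
\end{theorem}

The important feature is that the list of metrics is \emph{finite}. The perturbation argument of \cite{IMN} finds a good metric somewhere along a path, and then needs a persistence theorem to obtain an open set of good metrics. Theorem \ref{Thm: connecting} says instead that finitely many translates of a closed set of good metrics cover an open set. That closed set must then have an interior point.

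\subsection{Further questions}

Our method does not tell us which of the $2^N$ metrics is the good one. It therefore leaves the following question open.

\begin{question}
Suppose $n+1\geq 8$. Does every smooth metric on $M$ admit connected minimal hypersurfaces of arbitrarily large area?
\end{question}

It also gives no control on how the large components are distributed.

\begin{question}
Suppose $n+1\geq 8$. Can the hypersurfaces in Theorem \ref{Thm: Hausdorff} be chosen connected, without a curvature assumption?
\end{question}

\subsection{Overview of proof.}

To prove Theorem \ref{Thm: connecting}, we regard the heights of the bumps as additional variables. Let $\sigma$ be a smooth step function rising from $0$ to $1$ on $[0,1]$, and let $g(t)=\exp(2\sum\sigma(t_i)\varphi_i)g$ for $t\in\R^N$. We apply min-max to the Allen--Cahn approximation of
\[
(\Sigma,t)\longmapsto \Area_{g(t)}(\Sigma)-\eta\sum_{i}t_i ,
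\]
where $\eta>0$ is small. At a critical point, $\Sigma$ is minimal for $g(t)$ and $n\sigma'(t_i)\int_\Sigma\varphi_i=\eta$ for every $i$. Hence $\Sigma$ meets every bump. As $\eta\to0$, for each $i$ either $\sigma(t_i)$ tends to $0$ or $1$, or $\varphi_i$ vanishes on the limit hypersurface. In the second case the height of the $i$-th bump is irrelevant. So the limit is minimal for some $g_I$.

The critical point is a mountain pass between a multiparameter sweepout placed at $t=0$ and the same sweepout placed at a large $t$. The lower bound for the pass comes from the Lusternik--Schnirelmann argument of Gromov \cite{Gro} and Guth \cite{Guth} (see also \cite{LMN}), applied where $N$ consecutive gaps between min-max values are small. Small spectral gaps were used to prove closing lemmas for area-preserving maps by Edtmair--Hutchings \cite{EH}.

For Theorem \ref{Thm: main}, suppose that all connected minimal hypersurfaces meeting a ball $B$ have bounded area. By Theorem \ref{Thm: Hausdorff}, there are finite disjoint families of them which become dense in $B$. We cut $M$ along such a family and minimize area in the pieces, as in Ilmanen \cite{Ilm} and Song \cite{Song}. To deal with sidedness we pair up homologous components using the finiteness of $H_n(M;\Z_2)$, a device that also appears in the cutting arguments of X.~Li and T.~Wang \cite{LiWang}. In the limit, $B$ is covered by disjoint stable minimal hypersurfaces. A barrier argument then produces a perimeter minimization problem, from a fixed countable list, with more than one solution. An argument in the style of Ma\~n\'e \cite{Mane} shows that this does not happen for a generic metric.

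\section{Preliminaries}

\subsection{Notations for geometric measure theory}

We refer to \cite{Simon} for background. For a Caccioppoli set $\Omega\subset M$ we use the following notations:
\begin{itemize}
\item $\Per(\Omega)$ and $\Per(\Omega;U)$: the perimeter in $M$ and in an open set $U$;
\item $\bd\Omega$: the reduced boundary, regarded as a mod $2$ cycle;
\item $\Omega^\circ$: the open set of points having a neighborhood contained in $\Omega$ up to a null set.
\end{itemize}
The mass of a mod $2$ cycle is denoted by $\mathbf M$. Homology and cohomology have $\Z_2$ coefficients, so $H_n(M)$ is a finite group. A null-homologous $n$-cycle of finite mass has the form $\bd\Omega$. By the isoperimetric inequality, cycles tending to zero in the flat topology eventually bound sets whose volumes tend to zero.

We will use the inequality
\begin{equation}\label{Eq: submodular}
\Per(F\cap F';U)+\Per(F\cup F';U)\leq \Per(F;U)+\Per(F';U).
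\end{equation}
Replacing $F'$ by its complement gives
\begin{equation}\label{Eq: posimodular}
\Per(F\setminus F';U)+\Per(F'\setminus F;U)\leq \Per(F;U)+\Per(F';U).
\end{equation}

\subsection{Singular minimal hypersurfaces}

For a compact set $\Sigma\subset M$, let $\reg\Sigma$ be the set of points near which $\Sigma$ is a smooth embedded hypersurface, and let $\sing\Sigma:=\Sigma\setminus\reg\Sigma$.

\begin{definition}\label{Def: minimal}
A \emph{minimal hypersurface} is a nonempty compact set $\Sigma=\overline{\reg\Sigma}$ with $\Area(\Sigma):=\mc H^n(\Sigma)<\infty$ such that
\begin{itemize}
\item the associated multiplicity one varifold is stationary;
\item $\sing\Sigma$ has Hausdorff dimension at most $n-7$, and is empty if $n\leq 6$.
\end{itemize}
Its \emph{index} is the Morse index of $\reg\Sigma$ with respect to compactly supported normal vector fields. It is \emph{stable} if the index is zero.
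\end{definition}

By the monotonicity formula, $\Sigma$ has finitely many components, each of which is a minimal hypersurface of area bounded below. Moreover, for $r\leq 1$,
\begin{equation}\label{Eq: tube}
\Vol\{x:\dist(x,\Sigma)<r\}\leq C r\Area(\Sigma).
\end{equation}
We say that two minimal hypersurfaces \emph{cross} if they meet transversally at a point which is regular for both.

\begin{lemma}\label{Lem: cross}
If $\Sigma$ is a connected minimal hypersurface, then $\reg\Sigma$ is connected. Two connected minimal hypersurfaces which do not cross are disjoint or equal.
\end{lemma}

\begin{proof}
Ilmanen \cite[Theorem A]{Ilm} proves the first statement. He also proves that if $\Sigma\cap\Sigma'\neq\emptyset$, then $\mc H^{n-2}(\Sigma\cap\Sigma')>0$. In that case there is a common regular point. If $\Sigma$ and $\Sigma'$ are tangent there, we write them locally as graphs, whose difference $v$ solves a linear elliptic equation. If $v\equiv0$, then $\Sigma=\Sigma'$ by unique continuation. Otherwise we apply Hopf's lemma on a ball in $\{v\neq0\}$ touching $\{v=0\}$. This gives a zero of $v$ with $\nabla v\neq0$, so the hypersurfaces cross.
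\end{proof}

\begin{theorem}[Schoen--Simon \cite{SS}, Sharp \cite{Sharp}, Dey {\cite[Theorem 1.3 and Section 6]{Dey}}]\label{Thm: compactness}
Let $g_j\to g$ smoothly, and let $\Sigma_j$ be minimal hypersurfaces for $g_j$ with area at most $A$ and index at most $k$. Then a subsequence converges in the Hausdorff distance to a minimal hypersurface $\Sigma$ for $g$ of index at most $k$. It converges as varifolds to $\Sigma$ with positive integer multiplicities. Away from at most $k$ points, the convergence is smooth and locally graphical over $\reg\Sigma$.
\end{theorem}

The references state this for connected hypersurfaces, and one applies it to each component. Here we use that limits of disjoint components cannot cross, by the graphical convergence. Lemma \ref{Lem: cross} then shows that
\begin{equation}\label{Eq: limits}
\text{limits of disjoint components are disjoint or equal.}
\end{equation}

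The next lemma keeps a minimal hypersurface away from the boundary of a uniformly mean convex set that contains it. Its proof is a standard use of distance barriers (cf.\ \cite{Esch}).

\begin{lemma}\label{Lem: barrier}
For every $c>0$ there is $\delta=\delta(M,g,c)>0$ with the following property. Let $K\subset M$ be open, and let $\Omega$ be a Caccioppoli set such that
\begin{equation}\label{Eq: outward}
\Per(\Omega\cup Z)-\Per(\Omega)\geq c\Vol(Z\setminus\Omega)\quad\text{for all Caccioppoli sets } Z\Subset K .
\end{equation}
Let $L\subset\Omega^\circ$ be a stable minimal hypersurface, and let $x$ be a point of $M\setminus\Omega^\circ$ nearest to $L$. If $x\in K$, then $\dist(x,L)\geq\delta$.
\end{lemma}

\begin{proof}
Let $\Ric\geq -C_0$ with $C_0>0$, and take $\delta$ smaller than $c/(2C_0)$ and than the injectivity radius. Suppose $d:=\dist(x,L)<\delta$, and let $y\in L$ be a point nearest to $x$. The ball $B_d(x)$ misses $L$. So the tangent cones of $L$ at $y$ lie in a half-space, and are therefore supported on a hyperplane. By \cite[Theorem 1]{SS}, $y\in\reg L$.

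Bend a small piece of $L$ around $y$ away from $x$, keeping it tangent to $L$ at $y$ and changing its second fundamental form there by $\beta$ times the identity, where $0<n\beta<c/2$. The bent piece has no focal point on the closed segment from $y$ to $x$. So the distance $\rho$ from it, measured along normal geodesics close to this segment, is smooth near $x$. These geodesics meet $L$, hence $\rho\geq\dist(\cdot,L)$ near $x$, with equality at $x$. In particular $\{\rho<d\}\subset\Omega^\circ$ near $x$. The Riccati equation gives $\Delta\rho(x)\leq n\beta+C_0d<c$.

Put $\tilde\rho:=\rho+\beta'\dist(\cdot,x)^2$ and $X:=\nabla\tilde\rho/|\nabla\tilde\rho|$. For small $\beta'>0$ we have $\divergence X<c$ on a small ball $B'\Subset K$ centered at $x$. For small $s>0$, the open set $Z:=B'\cap\{\tilde\rho<d+s\}$ satisfies $Z\setminus\Omega^\circ\Subset B'$. Also $\Vol(Z\setminus\Omega)>0$, because $x\in Z\setminus\Omega^\circ$. The divergence theorem on $Z\setminus\Omega$ now gives
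\[
\Per(\Omega\cup Z)-\Per(\Omega)\leq\int_{Z\setminus\Omega}\divergence X<c\Vol(Z\setminus\Omega),
\]
which contradicts \eqref{Eq: outward}.
\end{proof}

\subsection{The Allen--Cahn energy}

Fix a smooth even function $W$ with $W(s)=(1-s^2)^2/4$ on $[-1,1]$, with $W''>0$ on $[1,\infty)$, and with $W''$ constant near infinity. For $\eps>0$ and $u\in H^1(M)$, define
\[
\mu_{\eps,g}[u]:=\Big(\frac{\eps}{2}|\nabla u|_g^2+\frac{W(u)}{\eps}\Big)\,dv_g,\qquad E_{\eps,g}(u;U):=\mu_{\eps,g}[u](U),
\]
and $E_{\eps,g}(u):=E_{\eps,g}(u;M)$. The functional $E_{\eps,g}$ is even and $C^2$. It satisfies the Palais--Smale condition, its Hessians are Fredholm, and its critical points satisfy $|u|\leq1$. Put $e_0:=\int_{-1}^1\sqrt{2W}$.

\begin{theorem}[\cite{HT,TW,Wic,Gua,Gas}; see also \cite{Hie}]\label{Thm: AC}
Let $g_j\to g$ smoothly and $\eps_j\to0$. Let $u_j$ be critical points of $E_{\eps_j,g_j}$ with bounded energy and Morse index at most $k$. Then, along a subsequence, $\mu_{\eps_j,g_j}[u_j]\to e_0\|V\|$ for a stationary integral varifold $V$ in $(M,g)$. If $V\neq0$, then $\spt\|V\|$ is a minimal hypersurface of index at most $k$.
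\end{theorem}

\begin{remark}
Integrality is due to Hutchinson--Tonegawa, regularity to Tonegawa--Wickramasekera, Wickramasekera and Guaraco, and the index bound in this generality to Gaspar. These papers fix the metric, but their proofs apply unchanged to smoothly converging metrics. Indeed, the estimates on $u_j$ are local, with constants depending only on bounds for the metric and its derivatives. The first and second variation formulas pass to the limit, and the regularity theorem of \cite{Wic} is applied only to $V$, in the limit metric.
\end{remark}

Let $w$ be the class in $H^1$ of the double cover $H^1(M)\setminus\{0\}\to (H^1(M)\setminus\{0\})/\{\pm1\}$. We use the same letter for the corresponding class of any free $\Z_2$-space. For $p\geq0$ define
\[
c_\eps(p):=\inf\big\{c:\ w^p\neq0\text{ on }\{u\neq0: E_{\eps,g}(u)<c\}/\{\pm1\}\big\}.
\]
This sequence is nonnegative and nondecreasing. Since singular cycles have compact support, $w^p$ vanishes on the quotient of $\{u\neq0:E_{\eps,g}(u)<c_\eps(p)\}$. Gaspar--Guaraco \cite[Theorem 4]{GG} proved the sublinear bound
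\begin{equation}\label{Eq: sublinear}
\limsup_{\eps\to0}c_\eps(p)\leq C_*\,p^{\frac1{n+1}}\qquad\text{for all }p\geq1,
\end{equation}
where $C_*=C_*(M,g)$.

\begin{lemma}\label{Lem: ball}
For every smooth ball $B\subset M$ there is $\theta_0>0$ such that, for all small $\eps$, the set $\{u:E_{\eps,g}(u;B)<\theta_0\}$ does not contain $0$, and $w$ vanishes on its quotient.
\end{lemma}

\begin{proof}
It suffices to show that $\int_Bu\neq0$ on this set, since the sign of the integral then trivializes the double cover. Otherwise there are $\eps_j\to0$ and $u_j$ with $\int_Bu_j=0$ and $E_{\eps_j,g}(u_j;B)\to0$. Then $\int_BW(u_j)\to0$, so $|u_j|\to1$ in $L^2(B)$. With $\Psi(s):=\int_0^s\sqrt{2W}$ we also have $\int_B|\nabla\Psi(u_j)|\leq E_{\eps_j,g}(u_j;B)\to0$. By the Poincar\'e inequality, a subsequence of $\Psi(u_j)$ converges almost everywhere to a constant. So $u_j$ converges in $L^1(B)$ to $1$ or to $-1$, a contradiction.
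\end{proof}

If $\frac12g\leq g'\leq2g$, the measures $\mu_{\eps,g}[u]$ and $\mu_{\eps,g'}[u]$ are comparable up to a dimensional constant. Hence $C_*$ and $\theta_0$ can be chosen uniformly for such $g'$.

Finally, we recall the min-max principle with an index bound.

\begin{proposition}[cf.\ \cite{LS}, {\cite[Chapter 10]{Gho}}]\label{Prop: minmax}
Let $\mc X$ be a Hilbert space with a linear isometric involution. Let $\mc E\in C^2(\mc X)$ be invariant, satisfy the Palais--Smale condition, and have Fredholm Hessians. Let $D$ be a finite free $\Z_2$-complex of dimension $k$, and let $\Pi\neq\emptyset$ be the set of equivariant maps $D\to\mc X$ extending a given map $h_0$ on an invariant subcomplex. Suppose that
\[
\ell:=\inf_{h\in\Pi}\max_D\mc E\circ h>\max\mc E\circ h_0,
\]
and that no critical point at level $\ell$ is fixed by the involution. Then $\mc E$ has a critical point at level $\ell$ of Morse index at most $k$.
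\end{proposition}

\begin{proof}
Otherwise, by the Palais--Smale condition, all critical points at levels close to $\ell$ lie in a small neighborhood of the compact critical set at level $\ell$, on which the involution is free and the Hessian has index greater than $k$. An invariant Marino--Prodi perturbation \cite{MP}, as small as we like in $C^2$, makes them nondegenerate without lowering this index bound. For the perturbed functional, a sublevel set slightly above $\ell$ is obtained, up to equivariant deformation, from one slightly below $\ell$ by attaching free cells of dimension greater than $k$. An almost optimal $h\in\Pi$ can be pushed off these cells, keeping $h_0$ fixed. This contradicts the definition of $\ell$.
\end{proof}

\section{Min-max hypersurfaces through prescribed sets}

In this section we prove Theorem \ref{Thm: connecting}. Fix $g$ and $\varphi_1,\dots,\varphi_N$ as in its statement.

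\subsection{Min-max with a variable metric}

Choose a smooth function $\sigma:\R\to[0,1]$ with $\sigma=0$ on $(-\infty,0]$, $\sigma=1$ on $[1,\infty)$, and $\sigma'>0$ on $(0,1)$. For $t\in\R^N$ put
\[
f_t:=\sum_{i=1}^N\sigma(t_i)\varphi_i\geq0,\qquad g(t):=e^{2f_t}g .
\]
Given $\eps,\eta>0$, define on $\mc X:=H^1(M)\times\R^N$ the functional
\[
\mc E(u,t):=E_{\eps,g(t)}(u)-\eta\sum_{i=1}^Nt_i .
\]
It is $C^2$, has Fredholm Hessians, and is invariant under $(u,t)\mapsto(-u,t)$. From the formula
\begin{equation}\label{Eq: conformal}
E_{\eps,g(t)}(u)=\int_M\Big(e^{(n-1)f_t}\frac{\eps}{2}|\nabla u|_g^2+e^{(n+1)f_t}\frac{W(u)}{\eps}\Big)dv_g
\end{equation}
we obtain
\begin{equation}\label{Eq: t derivative}
\frac{\bd\mc E}{\bd t_i}=\sigma'(t_i)D_i-\eta,\qquad (n-1)\int\varphi_i\,d\mu\leq D_i\leq(n+1)\int\varphi_i\,d\mu,
\end{equation}
where $\mu=\mu_{\eps,g(t)}[u]$.

In particular $\bd\mc E/\bd t_i=-\eta$ whenever $t_i\notin(0,1)$. So every critical point has $t\in(0,1)^N$, and so does the tail of every Palais--Smale sequence. Along such a sequence the energy is therefore bounded, and a subsequence of the $t$'s converges to some $t'$. The functions then form a Palais--Smale sequence for $E_{\eps,g(t')}$. Thus $\mc E$ satisfies the Palais--Smale condition.

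\begin{proposition}\label{Prop: critical point}
There are $\eta_0,\Lambda>0$ and $k_0\in\mathbb N$ such that, for $0<\eta\leq\eta_0$ and all small $\eps$, the functional $\mc E$ has a critical point $(u,t)$ of Morse index at most $k_0$ with $E_{\eps,g(t)}(u)\leq\Lambda$. The same constants work for all metrics in a neighborhood of $g$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1.} \emph{Choice of a sweepout.}

Choose closed balls $B_i\subset\{\varphi_i>0\}$, and let $\theta_0$ satisfy Lemma \ref{Lem: ball} for all of them. Since $n\geq2$, formula \eqref{Eq: conformal} gives a constant $\kappa>0$, depending only on the $\varphi_i$ and $B_i$, such that
\begin{equation}\label{Eq: gain}
E_{\eps,g(t)}(u)\geq E_{\eps,g}(u)+\kappa E_{\eps,g}(u;B_i)\qquad\text{whenever }t_i\geq1 .
\end{equation}
Put $\theta:=\kappa\theta_0$ and $\eta_0:=\theta/(4N)$. Choose $m\in\mathbb N$ so large that
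\[
\Lambda_0:=C_*(mN)^{\frac1{n+1}}+1\leq m\theta/4 .
\]
By \eqref{Eq: sublinear}, $c_\eps(mN)\leq\Lambda_0$ for all small $\eps$. Hence there is $p\in\{0,N,\dots,(m-1)N\}$, possibly depending on $\eps$, such that $q:=p+N$ satisfies
\[
c_\eps(q)\leq c_\eps(p)+\theta/4 .
\]
The class $w^q$ pairs nontrivially with some singular $q$-cycle in the quotient of $\{u\neq0:E_{\eps,g}(u)<c_\eps(q)+\theta/4\}$. This gives a finite free $\Z_2$-complex $Y$ of dimension $q$, with $w^q\neq0$ on $Y/\Z_2$, and an odd continuous map $\Phi:Y\to H^1(M)$ such that
\begin{equation}\label{Eq: start}
\max_YE_{\eps,g}\circ\Phi\leq c_\eps(p)+\theta/2 .
\end{equation}

Take $t^*=(R,\dots,R)$ with $R>1$ so large that $\mc E(\Phi(y),t^*)\leq0$ for all $y\in Y$. Let $\Pi$ be the set of equivariant continuous maps $h:Y\times[0,1]\to\mc X$ with
\[
h(y,0)=(\Phi(y),0),\qquad h(y,1)=(\Phi(y),t^*),
\]
and let $\ell:=\inf_{h\in\Pi}\max\mc E\circ h$. Testing with $h(y,s)=(\Phi(y),st^*)$ gives
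\begin{equation}\label{Eq: upper}
\ell\leq \Lambda_1:=e^{(n+1)\max\sum_i\varphi_i}(\Lambda_0+\theta).
\end{equation}
Put $\Lambda:=\Lambda_1+\theta$. We take $\eps$ so small that $E_{\eps,g}(0)>\Lambda$.

\medskip
\noindent\textbf{Step 2.} \emph{A lower bound for $\ell$.}

\begin{claim}\label{Claim: LS}
The image of every $h\in\Pi$ contains a point $(u,t)$ with
\[
\max_it_i=1,\qquad E_{\eps,g}(u)\geq c_\eps(p),\qquad E_{\eps,g}(u;B_i)\geq\theta_0\ \text{ for all }i.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim: LS}]
Write $h=(u,t)$. Let $Q:=(Y/\Z_2)\times[0,1]$ and $Q_0:=(Y/\Z_2)\times\{0,1\}$. If the claim fails, then $Q$ is covered by the open sets
\[
O_*:=\{\max_it_i\neq1\},\qquad O_0:=\{E_{\eps,g}(u)<c_\eps(p)\},\qquad O_i:=\{E_{\eps,g}(u;B_i)<\theta_0\},
\]
where $1\leq i\leq N$. Over $O_0,\dots,O_N$ the odd map $u$ does not vanish, so it pulls $w$ back to the class $w$ of the cover $Y\times[0,1]\to Q$. Therefore $w^p$ lifts to $H^p(Q,O_0)$. By Lemma \ref{Lem: ball}, $w$ lifts to $H^1(Q,O_i)$ for each $i\geq1$.

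Let $e\in H^1(Q,Q_0)$ be the coboundary of the characteristic function of $(Y/\Z_2)\times\{1\}$. The set $O_*$ contains $Q_0$, and this function extends to the locally constant function on $O_*$ which equals $1$ exactly where $\max_it_i>1$. So $e$ lifts to $H^1(Q,O_*)$.

The cup product of all these lifts lies in $H^{q+1}(Q,Q)=0$. It maps to $w^q\smile e\in H^{q+1}(Q,Q_0)$, which is nonzero by the K\"unneth formula. This is a contradiction.
\end{proof}

At the point given by Claim \ref{Claim: LS}, some $t_i$ equals $1$ and $\sum_it_i\leq N$. By \eqref{Eq: gain},
\[
\ell\geq c_\eps(p)+\theta-N\eta\geq c_\eps(p)+3\theta/4 .
\]
By \eqref{Eq: start} and the choice of $t^*$, this exceeds the maximum of $\mc E\circ h$ on $Y\times\{0,1\}$.

\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.}

A critical point $(u,t)$ at level $\ell$ has $t\in(0,1)^N$, so $E_{\eps,g(t)}(u)\leq\ell+N\eta\leq\Lambda$ by \eqref{Eq: upper}. In particular $u\neq0$. Proposition \ref{Prop: minmax} now gives such a critical point of index at most $q+1\leq k_0:=mN+1$. The constants $\eta_0,\Lambda,k_0$ depend on $g$ only through $C_*$ and $\theta_0$, so they are locally uniform.
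\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{Thm: connecting}]
Fix $\eta\in(0,\eta_0]$, and let $(u_\eps,t_\eps)$ be given by Proposition \ref{Prop: critical point}. Restricting the Hessian to $H^1(M)\times\{0\}$, we see that $u_\eps$ is a critical point of $E_{\eps,g(t_\eps)}$ of index at most $k_0$. Along a sequence $\eps\to0$ we have $t_\eps\to t^\eta\in[0,1]^N$, and Theorem \ref{Thm: AC} gives a limit varifold $V_\eta$ in $(M,g(t^\eta))$. Passing to the limit in \eqref{Eq: t derivative} yields
\begin{equation}\label{Eq: balance}
\frac{\eta}{n+1}\leq e_0\,\sigma'(t_i^\eta)\int\varphi_i\,d\|V_\eta\|\leq\frac{\eta}{n-1}\qquad\text{for all }i .
\end{equation}
So $\Sigma_\eta:=\spt\|V_\eta\|$ meets each set $\{\varphi_i>0\}$. It is a minimal hypersurface for $g(t^\eta)$ with area at most $\Lambda/e_0$ and index at most $k_0$.

Now let $\eta\to0$. By Theorem \ref{Thm: compactness}, along a sequence we have $t^\eta\to t^0\in[0,1]^N$, and $\Sigma_\eta$ converges to a minimal hypersurface $\Sigma$ for $g(t^0)$ with the same bounds. By the Hausdorff convergence, $\Sigma$ meets every $\spt\varphi_i$. All multiplicities are at least one, so the upper bound in \eqref{Eq: balance} gives
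\[
\sigma'(t^0_i)\int_\Sigma\varphi_i\,d\mc H^n=0 .
\]
Hence $\varphi_i$ vanishes on $\Sigma$ whenever $0<t_i^0<1$.

Let $I:=\{i:t^0_i>0\}$. Then $g_I=e^{2f}g(t^0)$, where
\[
f=\sum_{i\in I}\big(1-\sigma(t_i^0)\big)\varphi_i
\]
is nonnegative and vanishes on $\Sigma$. Thus the $g_I$-area of any deformation of $\Sigma$ is at least its $g(t^0)$-area, with equality for $\Sigma$ itself. It follows that $\Sigma$ is stationary for $g_I$ with the same area, and that its second variation for $g_I$ is no smaller than for $g(t^0)$. So $\Sigma$ is a minimal hypersurface for $g_I$ whose area and index are at most $k:=\max\{\Lambda/e_0,k_0\}$.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Cutting and minimizing}

We first replace a family of disjoint minimal hypersurfaces by a family of stable ones, to which Theorem \ref{Thm: compactness} can be applied.

\begin{lemma}\label{Lem: cutting}
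Let $\Sigma$ be a minimal hypersurface. Suppose that each component of $\Sigma$ has area at most $A$ and is homologous mod $2$ to another component. Then there is a stable minimal hypersurface $S$ such that
\begin{itemize}
\item[(i)] each component of $S$ has area at most $A$;
\item[(ii)] $S$ meets every connected open set that meets two components of $\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Call the components of $M\setminus\Sigma$ \emph{chambers}. Each component $\Gamma$ of $\Sigma$, together with another one, bounds a union of chambers. Since $\reg\Gamma$ is connected, it is therefore two-sided, and its two sides lie in two different chambers. For each such chamber $G$, minimize
\[
J_\Gamma(F):=\mathbf M(\Gamma+\bd F)
\]
among Caccioppoli sets $F\subset G$. Choose a minimizer $F=F(\Gamma,G)$ of least volume, and let $T=T(\Gamma,G)\subset\overline G$ be the support of $\Gamma+\bd F$. It may be empty. Comparison with $F=\emptyset$ shows that the minimum is at most $A$.

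\medskip
\noindent\textbf{Step 1.} \emph{If $T\neq\emptyset$, it is a stable minimal hypersurface.}

In $G$, the set $F$ locally minimizes perimeter. So $T\cap G$ is smooth and minimal outside a set of dimension at most $n-7$.

Let $x\in\overline G\cap\reg\Sigma$. Near $x$, the chamber $G$ is one side of $\Sigma$. The cycle $\Gamma+\bd F$ is there the boundary of $\Omega:=G\setminus F$ if $x\in\Gamma$, and of $\Omega:=F$ if $x\notin\Gamma$. In both cases $\Omega$ minimizes perimeter near $x$ among subsets of $G$. A small piece of a smooth minimal hypersurface is area minimizing, so by \eqref{Eq: submodular}, intersecting a local competitor with $G$ does not increase its perimeter. Hence $\Omega$ minimizes near $x$ without any constraint. If $x\in T$, the tangent cones of $T$ at $x$ lie in a half-space, so $x$ is a regular point of $T$. By the strong maximum principle,
\begin{equation}\label{Eq: touching}
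\text{near each point of $\reg\Sigma$, the set $T$ is either empty or equal to $\Sigma$.}
\end{equation}

For $x\in\sing\Sigma$, comparison with $F\setminus B_r(x)$ bounds the mass of $\Gamma+\bd F$ in $B_r(x)$ by $Cr^n$. Since $\mc H^{n-1}(\sing\Sigma)=0$, a cutoff argument shows that $T$ is stationary across $\sing\Sigma$. Thus $T$ is a minimal hypersurface of area at most $A$.

By \eqref{Eq: touching} and Lemma \ref{Lem: cross}, each component of $T$ either lies in $G$ or is a component of $\Sigma$. In the first case it is stable by minimality. In the second case all variations into $G$ are admissible, so the stability inequality holds for nonnegative test functions. Replacing a test function by its absolute value, we see that it holds for all of them.

\medskip
\noindent\textbf{Step 2.} \emph{The hypersurfaces $T(\Gamma,G)$ do not cross each other.}

A crossing produces an $(n-1)$-dimensional set of transversal intersection points. By \eqref{Eq: touching}, one of these lies in a chamber $G$. So it suffices to show that $F:=F(\Gamma,G)$ and $F':=F(\Gamma',G)$ are disjoint up to a null set when $\Gamma\neq\Gamma'$.

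Let $\Sigma_G:=\overline G\cap\reg\Sigma$, and let $a,a':\Sigma_G\to\{0,1\}$ be the traces of the characteristic functions of $F,F'$ from $G$. Then
\[
J_\Gamma(F)=\Per(F;G)+\int_\Gamma(1-a)+\int_{\Sigma_G\setminus\Gamma}a .
\]
Replace $(F,F')$ by $(F\setminus F',F'\setminus F)$ in the sum $J_\Gamma(F)+J_{\Gamma'}(F')$. The interior terms do not increase, by \eqref{Eq: posimodular}. On $\Gamma$ the total integrand is unchanged, since
\[
1-a(1-a')+a'(1-a)=(1-a)+a',
\]
and likewise on $\Gamma'$. On the rest of $\Sigma_G$ it does not increase. So $F\setminus F'$ is again a minimizer of $J_\Gamma$. As $F$ has least volume, $F\cap F'$ is a null set.

\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.}

Let $S$ be the union of the finitely many sets $T(\Gamma,G)$. By Step 2 and Lemma \ref{Lem: cross}, any two of their components are disjoint or equal. It remains to prove (ii), which also shows that $S\neq\emptyset$.

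Let $U$ be a connected open set meeting two components of $\Sigma$. Join regular points of these components by a path in $U$ that avoids $\sing\Sigma$ and is transversal to $\reg\Sigma$. Some subarc $\gamma$ joins a point $x$ of a component $\Gamma$ to a point $x'$ of a different component, and has its interior in a chamber $G$. Suppose that $T(\Gamma,G)$ misses $\gamma$. Then $F(\Gamma,G)$ fills $G$ near $x$, is empty near $x'$, and has no boundary near the interior of $\gamma$. This is impossible.
\end{proof}

\subsection{Stable hypersurfaces filling a ball}

Fix a countable basis of coordinate balls for $M$, and let $\mc P$ be the countable family of finite unions of their closures.

\begin{definition}
Given disjoint $P,P^*\in\mc P$, a \emph{least cut} for $(P,P^*)$ is a set of least perimeter among all Caccioppoli sets $\Omega$ with $P\subset\Omega\subset M\setminus P^*$. A metric has \emph{unique cuts} if, for every such pair, all least cuts have the same boundary.
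\end{definition}

\begin{lemma}\label{Lem: unique}
A generic metric in $\mc M$ has unique cuts.
\end{lemma}

\begin{proof}
Fix $(P,P^*)$, a function $\psi$ in a countable $C^0$-dense subset of $C^\infty(M)$, and $j\in\mathbb N$. Let $\mc Z$ be the set of metrics having two least cuts $\Omega,\Omega'$ for $(P,P^*)$ with
\[
\Big|\int_{\bd\Omega}\psi\,d\mc H^n_g-\int_{\bd\Omega'}\psi\,d\mc H^n_g\Big|\geq\frac1j .
\]
It suffices to prove that $\mc Z$ is closed and has empty interior.

The least perimeter depends continuously on the metric. So if $g_k\to g$, least cuts for $g_k$ subconverge in $L^1$ to a least cut for $g$, and their perimeters converge. Their perimeter measures then converge weakly. Hence $\mc Z$ is closed.

Given $g$, let $g_s:=e^{2s\psi/n}g$, and let $m(s)$ be the least perimeter for $g_s$. The function $m$ is locally Lipschitz, so it is differentiable at almost every $s_0$. If $\Omega$ is a least cut for $g_{s_0}$, the smooth function $s\mapsto\int_{\bd\Omega}e^{s\psi}d\mc H^n_g$ touches $m$ from above at $s_0$. At a point of differentiability we get
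\[
\int_{\bd\Omega}\psi\,d\mc H^n_{g_{s_0}}=m'(s_0)
\]
for every least cut $\Omega$. So $g_{s_0}\notin\mc Z$, and $s_0$ can be taken arbitrarily small.
\end{proof}

\begin{proposition}\label{Prop: filling}
Let $\mc L$ be a family of pairwise disjoint, connected, stable minimal hypersurfaces in $(M,g)$ with bounded area. Suppose that $\mc L$ is compact in the Hausdorff distance and covers an open ball $B$. Then $g$ does not have unique cuts.
\end{proposition}

\begin{proof}
We call the elements of $\mc L$ \emph{leaves}.

\medskip
\noindent\textbf{Step 1.} \emph{Good leaves.}

For $x\in B$, let $L_x$ be the leaf through $x$. Since this leaf is unique and $\mc L$ is compact, $L_x$ depends continuously on $x$. By Theorem \ref{Thm: compactness}, the function $x\mapsto\Area(L_x)$ is lower semicontinuous, so it is continuous at a residual set of points of $B$. Call a leaf \emph{good} if it contains such a point. Each leaf is nowhere dense, so there are uncountably many good leaves.

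Suppose that $L$ is good and $L_j\to L$ in $\mc L$. The $L_j$ contain points converging to a continuity point on $L$, so $\Area(L_j)\to\Area(L)$. By Theorem \ref{Thm: compactness}, the convergence is then smooth with multiplicity one near $\reg L$. Any flat limit of the mod $2$ cycles $L_j$ therefore agrees with $L$ outside $\sing L$, and hence equals $L$. Thus
\begin{equation}\label{Eq: flat}
L_j\to L\quad\text{as mod $2$ cycles.}
\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{Two homologous good leaves bound a least cut.}

Let $L\neq L'$ be homologous good leaves. Write $M\setminus(L\cup L')=K\sqcup K^*$, where $K$ and $K^*$ are open and $\bd K=\bd K^*=L+L'$. These sets have finitely many components, because each component contains one of the sides of $\reg L$ or $\reg L'$.

Choose a short arc $\gamma:[0,1]\to B$ with $\gamma(0)\in\reg L$ and $\gamma((0,1])\subset K$, and put $L_\tau:=L_{\gamma(\tau)}$. For $\tau>0$ the leaf $L_\tau$ is connected and disjoint from $L\cup L'$, so it lies in $K$. Define leaves $L'_\tau\subset K$ converging to $L'$ in the same way. Choose $P\in\mc P$ with $P\subset K$ whose interior contains $L_1\cup L_1'$.

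\begin{claim}\label{Claim: inward}
$\Per(K)\leq\Per(\Omega)$ whenever $P\subset\Omega\subset K$.
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim: inward}]
For $c>0$, let $\Omega_c$ minimize $\Per(\Omega)-c\Vol(\Omega)$ among sets with $P\subset\Omega\subset K$. It suffices to show that $\Omega_c=K$ up to a null set, and then to let $c\to0$. Note that $\Omega_c$ satisfies \eqref{Eq: outward}.

The set of $\tau\in(0,1]$ with $L_\tau\subset\Omega_c^\circ$ is open and contains $1$. It is also closed in $(0,1]$. Indeed, suppose that $\tau_j\to\tau>0$, with $L_{\tau_j}\subset\Omega_c^\circ$ and $L_\tau\not\subset\Omega_c^\circ$. Then $\dist(L_{\tau_j},M\setminus\Omega_c^\circ)\to0$. The nearest points of $M\setminus\Omega_c^\circ$ approach the compact set $L_\tau\subset K$, so they eventually lie in $K$. This contradicts Lemma \ref{Lem: barrier}. Hence $L_\tau\subset\Omega_c^\circ$ for all $\tau\in(0,1]$, and similarly $L'_\tau\subset\Omega_c^\circ$.

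By \eqref{Eq: flat}, for small $\tau$ there are Caccioppoli sets $K_\tau$ with
\[
\bd K_\tau=L_\tau+L'_\tau,\qquad \Vol(K_\tau\triangle K)\to0\quad\text{as }\tau\to0 .
\]
The set $K_\tau$ has no boundary in $K^*$, so it is null or full in each component of $K^*$. For small $\tau$ it must be null in all of them, that is, $K_\tau\subset K$. So $\Omega_c\cup K_\tau$ is a competitor for $\Omega_c$. Since the support of $\bd K_\tau$ lies in $\Omega_c^\circ$, we have $\Per(\Omega_c\cup K_\tau)\leq\Per(\Omega_c)$. By minimality, $\Vol(K_\tau\setminus\Omega_c)=0$. Letting $\tau\to0$ gives $\Omega_c=K$.
\end{proof}

The same construction gives $P^*\in\mc P$, with $P^*\subset K^*$, for which Claim \ref{Claim: inward} holds in $K^*$. Now let $P\subset\Omega\subset M\setminus P^*$. Then
\[
\Per(K)\leq\Per(\Omega\cap K),\qquad \Per(K)=\Per(K^*)\leq\Per(K^*\setminus\Omega)=\Per(\Omega\cup K).
\]
Adding these and using \eqref{Eq: submodular}, we get $\Per(K)\leq\Per(\Omega)$. So $K$ is a least cut for $(P,P^*)$.

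\medskip
\noindent\textbf{Step 3.} \emph{Counting.}

Since $H_n(M)$ is finite, some homology class contains uncountably many good leaves. Fix one of them as $L'$ and let $L$ run over the others. Step 2 gives uncountably many least cuts with pairwise different boundaries. There are only countably many pairs $(P,P^*)$, so two of these least cuts belong to the same pair.
\end{proof}

\subsection{Main theorems}

\begin{proof}[Proof of Theorem \ref{Thm: Hausdorff}]
Let $B_1,\dots,B_N$ be balls in the countable basis. For $k\in\mathbb N$, let $\mc G_k\subset\mc M$ be the set of metrics having a minimal hypersurface, of area and index at most $k$, that meets every $\overline{B_i}$. By Theorem \ref{Thm: compactness}, $\mc G_k$ is closed. We show that the union of the interiors of the $\mc G_k$ is dense.

Let $\mc U\subset\mc M$ be open and let $g\in\mc U$. Choose nonnegative $\varphi_i\in C_c^\infty(B_i)\setminus\{0\}$ so small that $g_I\in\mc U$ for all $I$. Each map $g'\mapsto g'_I$ is a homeomorphism of $\mc M$. By Theorem \ref{Thm: connecting}, there are $k$ and an open neighborhood $\mc O$ of $g$, sent into $\mc U$ by all these maps, such that
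\[
\mc O\subset\bigcup_{I\subset\{1,\dots,N\}}\{g'\in\mc M: g'_I\in\mc G_k\}.
\]
This is a finite union of closed sets, so one of them has an interior point in $\mc O$. Hence $\mc G_k$ has an interior point in $\mc U$.

Intersecting over the countably many finite families of basis balls, we obtain a residual set of metrics. For each of these metrics, every finite family of closed basis balls is met by a single minimal hypersurface. The theorem follows by taking finite covers of $M$ by smaller and smaller balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
By Theorem \ref{Thm: Hausdorff} and Lemma \ref{Lem: unique}, a generic metric $g$ has unique cuts and admits minimal hypersurfaces $\Sigma^k\to M$. Fix such a metric. Suppose that there are a ball $B$ and $A>0$ such that every connected minimal hypersurface meeting $B$ has area at most $A$.

Let $B'\subset B$ be any ball. The components of $\Sigma^k$ that meet $B'$ have area at most $A$, and their union becomes dense in $B'$. By \eqref{Eq: tube}, their number tends to infinity.

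Keep only the components of $\Sigma^k$ that meet $B$. Then discard each one that is homologous to none of the others; there are at most $\#H_n(M)$ of these. Call the result $\widetilde\Sigma^k$. Every ball $B'\subset B$ still meets at least two components of $\widetilde\Sigma^k$ for large $k$. Lemma \ref{Lem: cutting} gives stable minimal hypersurfaces $S^k$, with components of area at most $A$, such that every ball $B'\subset B$ meets $S^k$ for large $k$.

Let $\mc L_k$ be the set of components of $S^k$. It is a finite subset of the compact metric space of nonempty compact subsets of $M$. After passing to a subsequence, $\mc L_k$ converges to a compact subset $\mc L$ of that space. By Theorem \ref{Thm: compactness}, the elements of $\mc L$ are connected stable minimal hypersurfaces of area at most $A$. They are pairwise disjoint by \eqref{Eq: limits}, and they cover $B$ because $S^k$ becomes dense in $B$. Proposition \ref{Prop: filling} now says that $g$ does not have unique cuts, which is a contradiction.
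\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm} F. J. Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.

\bibitem{CM2} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. \textbf{191} (2020).

\bibitem{CM1} O. Chodosh and C. Mantoulidis, \emph{Minimal hypersurfaces with arbitrarily large area}, Int. Math. Res. Not. (2021); arXiv:1901.05893.

\bibitem{Dey} A. Dey, \emph{Compactness of certain class of singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations \textbf{61} (2022); arXiv:1901.05840.

\bibitem{EH} O. Edtmair and M. Hutchings, \emph{PFH spectral invariants and $C^\infty$ closing lemmas}, arXiv:2110.02463.

\bibitem{Esch} J.-H. Eschenburg, \emph{Maximum principle for hypersurfaces}, Manuscripta Math. \textbf{64} (1989).

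\bibitem{Gas} P. Gaspar, \emph{The second inner variation of energy and the Morse index of limit interfaces}, J. Geom. Anal. \textbf{30} (2020); arXiv:1710.04719.

\bibitem{GG} P. Gaspar and M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations \textbf{57} (2018); arXiv:1608.06575.

\bibitem{Gho} N. Ghoussoub, \emph{Duality and perturbation methods in critical point theory}, Cambridge University Press, 1993.

\bibitem{Gro} M. Gromov, \emph{Dimension, non-linear spectra and width}, Lecture Notes in Math. \textbf{1317}, Springer, 1988.

\bibitem{Gua} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018).

\bibitem{Guth} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009).

\bibitem{Hie} F. Hiesmayr, \emph{Spectrum and index of two-sided Allen--Cahn minimal hypersurfaces}, Comm. Partial Differential Equations \textbf{43} (2018).

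\bibitem{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000).

\bibitem{Ilm} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations \textbf{4} (1996).

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018).

\bibitem{LS} A. C. Lazer and S. Solimini, \emph{Nontrivial solutions of operator equations and Morse indices of critical points of min-max type}, Nonlinear Anal. \textbf{12} (1988).

\bibitem{LiWang} X. Li and T. Wang, \emph{Infinite existence of equivariant minimal hypersurfaces}, arXiv:2604.13422.

\bibitem{Li2} Y. Li, \emph{On the existence of minimal hypersurfaces with arbitrarily large area and Morse index}, Geom. Topol. \textbf{26} (2022); arXiv:2001.07689.

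\bibitem{Li1} Y. Li, \emph{Existence of infinitely many minimal hypersurfaces in higher-dimensional closed manifolds with generic metrics}, J. Differential Geom. \textbf{124} (2023); arXiv:1901.08440.

\bibitem{LW8} Y. Li and Z. Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, Invent. Math. \textbf{240} (2025).

\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. \textbf{187} (2018).

\bibitem{Mane} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity \textbf{9} (1996).

\bibitem{MP} A. Marino and G. Prodi, \emph{Metodi perturbativi nella teoria di Morse}, Boll. Un. Mat. Ital. \textbf{11} (1975).

\bibitem{MN} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017).

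\bibitem{MNS} F. C. Marques, A. Neves and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. \textbf{216} (2019).

\bibitem{Pitts} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981).

\bibitem{Sharp} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. \textbf{106} (2017).

\bibitem{Simon} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Song} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023).

\bibitem{StS} J. Stevens and A. Sun, \emph{Existence of minimal hypersurfaces with arbitrarily large area and possible obstructions}, J. Funct. Anal. \textbf{287} (2024); arXiv:2112.02389.

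\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. \textbf{668} (2012).

\bibitem{White} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991).

\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. \textbf{179} (2014).

\bibitem{Yau} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, Princeton University Press, 1982.

\bibitem{Zhou1} X. Zhou, \emph{Min-max hypersurface in manifold of positive Ricci curvature}, J. Differential Geom. \textbf{105} (2017).

\bibitem{Zhou2} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. \textbf{192} (2020).

\end{thebibliography}

\end{document}
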